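\documentclass[12pt]{amsart}
\usepackage{a4wide,amsthm,amsmath,amssymb}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\half}{\tfrac12}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Selberg's central limit theorem in arbitrary degree]{A lower bound in Selberg's central limit theorem for $L$-functions of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L(s)$ be the $L$-function of a unitary cuspidal automorphic representation of $\mathrm{GL}(d)$ over $\mathbb Q$, $d\ge2$. It is shown unconditionally that the proportion of $t$ in $[T,2T]$ with
\[ \log|L(\half+it)|>u\sqrt{\half\log\log T} \]
is at least $2/d-o(1)$ times the Gaussian tail at $u$. In particular, $|L(1/2+it)|>1$ for a proportion at least $1/d-o(1)$ of all $t$. A lower bound of Gaussian order persists up to values of size $(\log T)^B$, for any $B$. Both results have versions for intervals of length $T^\theta$, $\theta>0$. The proof uses no mean value of $L$ itself and no information about its zeros. It rests on an inequality for the level sets of subharmonic functions.
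\end{abstract}

\maketitle

\section{Introduction}

This paper gives lower bounds for the measure of the set on which an $L$-function is large on the critical line. We consider Dirichlet series $L(s)=\sum a(n)n^{-s}$ with the following two properties.
\begin{itemize}
\item[(A)] $L$ is meromorphic in $\mathbb C$, has finitely many poles and polynomial growth in vertical strips, and satisfies $L(s)=X(s)\overline{L(1-\bar s)}$, where
\[ X(s)=\varepsilon_L Q^{1-2s}\prod_{j}\frac{\Gamma(\alpha_j(1-s)+\bar\mu_j)}{\Gamma(\alpha_js+\mu_j)},\qquad |\varepsilon_L|=1,\quad Q,\alpha_j>0. \]
The product is finite and nonempty, and $d:=2\sum\alpha_j$ is the degree of $L$.
\item[(B)] For $\Real s>1$ we have $\log L(s)=\sum b(n)n^{-s}$, where $b$ is supported on prime powers and, for some $\delta,\kappa>0$,
\[ b(n)\ll n^{1/2-\delta},\qquad \sum_{n\le x}\frac{|b(n)|^2}{n}=\kappa\log\log x+O(1). \]
\end{itemize}
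By (B) and the Cauchy--Schwarz inequality, both series converge absolutely for $\Real s>1$.

These conditions hold, with $\kappa=1$, for the standard $L$-function of every unitary cuspidal automorphic representation of $\mathrm{GL}(d)$ over $\mathbb Q$. Here the pointwise bound is due to Luo, Rudnick, and Sarnak \cite{LRS} and M\"uller and Speh \cite{MS}. The asymptotic formula follows from Rankin--Selberg theory and Hypothesis H, which Jiang \cite{J} has proved for all $d$. The conditions also hold for all Dedekind zeta functions, and for every function in the Selberg class that obeys Selberg's conjecture $\sum_{p\le x}|a(p)|^2/p=\kappa\log\log x+O(1)$ with $\kappa>0$.

We fix $0<\theta\le1$ and write
\[ H=T^\theta,\qquad I=[T,T+H],\qquad \LL=\log\log T,\qquad \Phi(u)=\frac1{\sqrt{2\pi}}\int_u^\infty e^{-x^2/2}\,dx. \]
The Lebesgue measure of a set $\mathcal E$ is denoted by $|\mathcal E|$.

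\begin{theorem}\label{main}
Let $L$ satisfy $\operatorname{(A)}$ and $\operatorname{(B)}$, and put $\mathcal B(V):=\{t\in I:\log|L(1/2+it)|>V\}$. For every real $u$,
\begin{equation}\label{clt}
\liminf_{T\to\infty}\frac1H\Big|\mathcal B\big(u\sqrt{\kappa\LL/2}\big)\Big|\ge\min\Big(1,\frac{2\theta}{d}\Big)\,\Phi(u).
\end{equation}
Moreover, for every $B>0$ and all large $T$,
\begin{equation}\label{ld}
\frac1H|\mathcal B(V)|\gg_{L,\theta,B}\Phi\Big(\frac{V}{\sqrt{\kappa\LL/2}}\Big)\qquad\text{uniformly for } V\le B\LL.
\end{equation}
\end{theorem}

For $\theta=1$, Selberg's central limit theorem asserts that the limit in \eqref{clt} exists and equals $\Phi(u)$. Selberg proved this for $\zeta(s)$, and for a general class of $L$-functions under a zero density hypothesis \cite{S1,S2}; see also Bombieri and Hejhal \cite{BH}. The hypothesis is known for $\mathrm{GL}(2)$ \cite{BLTZ}, and \eqref{clt} has the correct constant in that case. Both this approach and that of Radziwi\l\l\ and Soundararajan \cite{RS2} need a mollified second moment of $L$, which is not available for cuspidal $L$-functions of degree $d\ge3$.\footnote{The preprint \cite{D} states a central limit theorem for $\mathrm{GL}(3)$ on the Ramanujan conjecture. We have not verified it and do not use it.} For such functions it was not known, to our knowledge, that $|L(1/2+it)|>1$ on a set of positive proportion. For $\mathrm{GL}(3)$, \eqref{clt} gives this for a third of all $t$, and it gives $|L(1/2+it)|>(\log T)^{-\varepsilon}$ for two thirds of all $t$.

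Our starting point is the paper of Bondarenko, Heap, and Seip \cite{BHS}. They showed that the $q$th mean of $\sum_{n\le N}a(n)n^{-1/2-it}$ over the whole line is $\gg(\log N)^{\kappa q^2/4}$ for $L$-functions of this kind, as the moment conjectures suggest. Gun, Kumar, and Thakur \cite{GKT} recently proved the corresponding bound for $L$ itself on $[T,2T]$, for all $q>0$, by combining the methods of Heath-Brown \cite{HB} and of Heap and Soundararajan \cite{HS}. Without an upper bound for a higher moment, such an estimate could be caused by a few very large values. Theorem~\ref{main} shows that the values expected to produce the moment already suffice. Indeed, multiplying \eqref{ld} by $qe^{qV}$ and integrating over $\kappa q\LL/2-\sqrt\LL\le V\le\kappa q\LL/2$, we get
\[ \frac1H\int_I\min\Big(|L(\half+it)|,\,(\log T)^{\kappa q/2}\Big)^q dt\gg(\log T)^{\kappa q^2/4},\qquad q>0. \]
For $\zeta(s)$ on long intervals and $V\asymp\LL$, the bound \eqref{ld} is due to Arguin and Creighton \cite{AC}, following work of Arguin and Bailey \cite{AB} to the right of the critical line. Their proof uses twisted second and fourth moments of $\zeta(s)$.

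The idea behind \eqref{clt} is as follows. Subtract from $L$ a partial sum of length $T^\nu$ together with its reflection under the functional equation. After multiplication by $X^{-1/2}$, the remainder behaves like a function of exponential type $(d/2-\nu)\log T$. Where the partial sum is large and $L$ is not, the remainder has to cancel the partial sum. At such points it grows away from the critical line at the faster rate $(d/2)\log T$. Our basic inequality says that this is possible only if the remainder is also large on another set of comparable measure. Let $K_y(t):=y/(\pi(t^2+y^2))$ be the Poisson kernel.

\begin{theorem}\label{basic}
Let $\tau>0$, and let $W(t,y)$ be a continuous subharmonic function on $\mathbb R^2$ such that $W(t,y)\ge\tau|y|$, with equality outside a compact set. Put $v(t):=W(t,0)$. If $y,\eta>0$ and $K_y*v-v\ge\eta$ on a measurable set $\mathcal E$, then
\[ \eta\,|\mathcal E|\le\tau y\,\big|\{t\notin\mathcal E: v(t)>0\}\big|. \]
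\end{theorem}

This elementary inequality is in the spirit of the Plancherel--P\'olya inequality. The plan of comparing $L$ with a partial sum just to the right of the critical line goes back to the convexity method for moments \cite{HB}. The new point is to make the comparison for level sets.

We prove Theorem~\ref{basic} in Section~\ref{sbasic} and Theorem~\ref{main} in Section~\ref{smain}. The latter proof uses a lemma about partial sums, which is established in Section~\ref{spartial}. Section~\ref{sfinal} comments on what remains open.

\section{Proof of Theorem~\ref{basic}}\label{sbasic}

\begin{proof}[Proof of Theorem~\ref{basic}]
The function $W(t,y')-\tau y'$ is bounded and subharmonic for $y'>0$. It is therefore majorized by the Poisson integral of its boundary values, so that
\[ W(t,y/2)\le\tau y/2+K_{y/2}*v(t). \]
In the half-plane $y'<y/2$, the function $W(t,y')-\tau(y/2-y')$ is bounded and subharmonic. The same principle gives
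\[ v(t)\le\tau y/2+K_{y/2}*W(\cdot,y/2)(t)\le\tau y+K_y*v(t). \]
Thus $K_y*v-v$ is at least $-\tau y$ where $v>0$. It is nonnegative where $v=0$, and it is at least $\eta$ on $\mathcal E$. Its integral over $\mathbb R$ is zero, and the result follows.
\end{proof}

We next adapt this to functions that are controlled only near $I$. Fix $A\ge1$, and put
\[ I^*:=[T-\log T,\,T+H+\log T],\qquad \mathcal R:=\{\half+y+it:\ |y|\le A,\ t\in I^*\}. \]
For large $T$, the function $X$ has no zeros or poles in $\mathcal R$. We have $X(s)\overline{X(1-\bar s)}=1$ and, by Stirling's formula,
\begin{equation}\label{stirling}
|X(\half+y+it)|\asymp T^{-dy}\quad\text{in }\mathcal R.
\end{equation}

For a fixed real $\nu$, we call $F$ \emph{$\nu$-admissible} if it is holomorphic near $\mathcal R$, is bounded on $\mathcal R$ by a fixed power of $T$, and satisfies $|F(1/2+A+it)|\le T^{-\nu A}$ for $t\in I^*$. We use the harmonic function
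\[ h(t,y):=\cos(y/A)\big(e^{(T-t)/A}+e^{(t-T-H)/A}\big). \]
For $|y|\le A$, it is positive, at most $2$ when $t\in I$, and at least $T^{1/A}/2$ at the endpoints of $I^*$. Set
\[ v_F(t):=\big(\log|F(\half+it)|-h(t,0)\big)^+\quad\text{for } t\in I^*, \]
and $v_F(t):=0$ elsewhere. For large $T$, this is a continuous function.

\begin{lemma}\label{major}
If $F$ is $\nu$-admissible and $T$ is large, then for $t\in I$ and $0<y\le A$,
\[ \log|F(\half+y+it)|+\nu y\log T\le K_y*v_F(t)+2. \]
\end{lemma}

\begin{proof}
The function $(\log|F(1/2+y+it)|+\nu y\log T-h(t,y))^+$ is subharmonic in the right half of $\mathcal R$. It equals $v_F$ when $y=0$ and vanishes on the other three sides. By the maximum principle, it is at most $K_y*v_F(t)$.
\end{proof}

\begin{lemma}\label{level}
Let $F$ be $\nu$-admissible with $\nu<d/2$, and suppose that $F(s)=X(s)\overline{F(1-\bar s)}$. If $T$ is large and $K_y*v_F-v_F\ge\eta>0$ on a measurable set $\mathcal E\subset I$, then
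\[ \eta|\mathcal E|\le\Big(\Big(\frac d2-\nu\Big)\log T+O(1)\Big)\,y\,\Big(\big|\{t\in I\setminus\mathcal E:|F(\half+it)|>1\}\big|+2\log T\Big). \]
\end{lemma}

\begin{proof}
The function $U:=\log|F|-\frac12\log|X|-h$ is subharmonic in $\mathcal R$, and it is even in $y$ by the functional equation. Let $\tau=(d/2-\nu)\log T+C$ with $C$ a large constant. By \eqref{stirling}, $U<\tau A$ when $|y|=A$. Also $U<0$ on the other two sides of $\mathcal R$. Hence the function equal to $\max(U,\tau|y|)$ in $\mathcal R$ and to $\tau|y|$ outside $\mathcal R$ satisfies the hypotheses of Theorem~\ref{basic}. Its restriction to $y=0$ is $v_F$, because $|X|=1$ there.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{smain}

Fix $0<\nu<\nu_1<\nu_2<\min(\theta,d/2)$ and a smooth function $0\le w\le1$, supported in $[-1,\nu_2]$ and equal to $1$ on $[0,\nu_1]$. We define
\[ D(s):=\sum_n a(n)\,w\Big(\frac{\log n}{\log T}\Big)n^{-s},\qquad D^*(s):=X(s)\overline{D(1-\bar s)}. \]
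Since $\sum|a(n)|n^{-3/2}<\infty$, we have for $s\in\mathcal R$ with $\Real s=1/2+A$ that
\[ L(s)-D(s)\ll T^{-\nu_1(A-1)},\qquad D^*(s)\ll T^{-dA+\nu_2(A+1)}\le T^{-\nu_1(A-1)}. \]
We fix $A$ so large that on this segment
\begin{equation}\label{far}
|L(s)|\le2,\qquad |L(s)-D(s)|+|D^*(s)|\ll T^{-\nu A-1}.
\end{equation}

Let $Y$ be a parameter, and put $y:=Y/\log T$ and $s_0:=1/2+y$. Given a real function $S$ on $I$, we call $t\in I$ \emph{regular} if
\begin{gather}
|D(s_0+it)|\ge\tfrac13e^{S(t)},\qquad |D(\half+it)|\le e^{S(t)+\sqrt Y},\label{r1}\\
\int_{\mathbb R}K_y(r)\log^+\big(e^{-S(t)}|D(\half+it+ir)|\big)\,dr\le\sqrt Y.\label{r2}
\end{gather}
The next lemma contains all the arithmetic that we need. It concerns Dirichlet polynomials of length less than $H$.

\begin{lemma}\label{regular}
\textup{(i)} Let $Y=\LL^{1/4}$ and $\varepsilon>0$. There are functions $S=S_T$ such that $S/\sqrt{\kappa\LL/2}$ is asymptotically standard normal on $I$ and, for large $T$, the irregular points have measure at most $\varepsilon H$.

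\textup{(ii)} Let $\nu_2\le\theta/10$ and $B>0$. There is $R\ge1$ such that, for every sufficiently large fixed $Y$ and all large $T$, some function $S$ satisfies
\[ \big|\{t\in I\text{ regular}:|S(t)-x|\le R\}\big|\gg_Y H\LL^{-1/2}e^{-x^2/(\kappa\LL)}\qquad(0\le x\le B\LL). \]
\end{lemma}

\begin{proof}[Proof of \eqref{clt}]
Let $V=u\sqrt{\kappa\LL/2}$, $\mathcal B=\mathcal B(V)$, and $\Delta=\LL^{1/3}$. Take $Y$ and $S$ from Lemma~\ref{regular}(i). Then $Y=o(\Delta)$ and $\Delta=o(\sqrt\LL)$.

We first show that, outside $\mathcal B$, the function $L$ is seldom large on the line $\Real s=s_0$. The function $F_1:=e^{-V}L$ is $(-1)$-admissible, and $v_{F_1}=0$ on $I\setminus\mathcal B$. By Lemma~\ref{level}, the set
\[ \mathcal E:=\{t\in I\setminus\mathcal B:K_y*v_{F_1}(t)\ge\Delta\} \]
has measure $O(HY/\Delta)=o(H)$. Lemma~\ref{major} gives
\begin{equation}\label{Lsmall}
\log|L(s_0+it)|\le V+\Delta+Y+2\qquad(t\in I\setminus(\mathcal B\cup\mathcal E)).
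\end{equation}

Let $\mathcal S$ be the set of regular $t\in I\setminus(\mathcal B\cup\mathcal E)$ with $S(t)\ge V+2\Delta$. Then
\begin{equation}\label{Slow}
|\mathcal S|\ge\Phi(u)H-|\mathcal B|-\varepsilon H-o(H).
\end{equation}
To bound $|\mathcal S|$ from above, we consider
\[ G:=L-D-D^*,\qquad F_2:=\tfrac13e^{-V}G. \]
The function $F_2$ satisfies the functional equation, and it is $\nu$-admissible by \eqref{far}.

Let $t\in\mathcal S$. By \eqref{Lsmall}, $L(s_0+it)=o(e^{S(t)})$. Since $T^{\nu_2(s-1/2)}D(s)$ is bounded for $\Real s\le1/2$, Poisson majorization and \eqref{r2} give
\[ \log|D(\half-y+it)|\le\nu_2Y+S(t)+\sqrt Y. \]
As $\nu_2<d$, it follows from \eqref{stirling} that $D^*(s_0+it)=o(e^{S(t)})$. On the critical line, $|D^*|=|D|$. Therefore \eqref{r1} yields
\[ |G(s_0+it)|\ge\tfrac14e^{S(t)},\qquad |G(\half+it)|\le3e^{S(t)+\sqrt Y}. \]
The second bound shows that $v_{F_2}(t)\le S(t)-V+\sqrt Y$. The first bound and Lemma~\ref{major} show that $K_y*v_{F_2}(t)\ge S(t)-V+\nu Y-5$. Hence
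\begin{equation}\label{gain}
K_y*v_{F_2}-v_{F_2}\ge(\nu-o(1))Y\quad\text{on }\mathcal S.
\end{equation}

Now suppose that $t\in I\setminus(\mathcal S\cup\mathcal B\cup\mathcal E)$ is regular and that $|F_2(1/2+it)|>1$. Then $|D(1/2+it)|>e^V$, and so $V-\sqrt Y<S(t)<V+2\Delta$. Such $t$ have measure $o(H)$, because $S$ is asymptotically normal. Lemma~\ref{level} and \eqref{gain} therefore give
\[ \nu|\mathcal S|\le\Big(\frac d2-\nu\Big)(|\mathcal B|+\varepsilon H)+o(H). \]
Together with \eqref{Slow}, this says that
\[ \nu\,\Phi(u)H\le\frac d2(|\mathcal B|+\varepsilon H)+o(H). \]
We let $T\to\infty$, then $\varepsilon\to0$, and finally $\nu\to\min(\theta,d/2)$.
\end{proof}

\begin{proof}[Proof of \eqref{ld}]
By monotonicity we may assume that $V\ge1$. Then $F_1=e^{-V}L$ is $0$-admissible. We take $\nu_2\le\theta/10$ and apply Lemma~\ref{regular}(ii) with $B+1$ in place of $B$. Let $\mathcal A_x$ be the set of regular $t$ with $|S(t)-x|\le R$. We claim that, if the constant $Y$ is large enough, then
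\begin{equation}\label{claim}
K_y*v_{F_1}>1\quad\text{on }\mathcal A_x\qquad\text{whenever } x\ge V+R+5.
\end{equation}

Suppose that $t\in\mathcal A_x$ and $K_y*v_{F_1}(t)\le1$. The function $F_3:=e^{-x}(L-D)$ is $\nu$-admissible by \eqref{far}, and
\[ v_{F_3}\le v_{F_1}+\log^+\big(e^{-x}|D(\half+i\,\cdot\,)|\big)+\log2. \]
By \eqref{r2}, $K_y*v_{F_3}(t)\le R+\sqrt Y+2$. Applying Lemma~\ref{major} to $F_1$ and $F_3$, we find that
\[ |D(s_0+it)|\le e^{V+3}+e^{x+R+\sqrt Y+4-\nu Y}<\tfrac13e^{x-R} \]
for large $Y$. This contradicts \eqref{r1} and proves \eqref{claim}.

Let $\mathcal A$ be the union of the disjoint sets $\mathcal A_x$ with $x=V+R+5+3Rj\le(B+1)\LL$, where $j=0,1,\dots$. Summing the bounds in Lemma~\ref{regular}(ii), we get
\[ |\mathcal A|\gg H\,\Phi\big(V/\sqrt{\kappa\LL/2}\big). \]
Since $v_{F_1}=0$ on $I\setminus\mathcal B(V)$, Lemma~\ref{level} and \eqref{claim} give $|\mathcal A\setminus\mathcal B(V)|\ll|\mathcal B(V)|+\log T$. The term $\log T$ is negligible because $|\mathcal A|\ge H(\log T)^{-O(1)}$.
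\end{proof}

\section{The distribution of the partial sums}\label{spartial}

It remains to prove Lemma~\ref{regular}. We use products of truncated exponentials, as in the work of Harper \cite{Ha} and of Radziwi\l\l\ and Soundararajan \cite{RS1}. Related weights were used for large deviations in \cite{AB,AC}. As in \cite{BHS}, we compute on the polytorus.

We first choose a large constant $\ell_*$, then $Y$ large in terms of $\ell_*$, and then $T$ large, with $Y\le\LL$. Unless otherwise indicated, constants may depend on $L,\theta,w,B$, but not on $\ell_*,Y,x,T$. For part (i) we set $B=1$.

Put $\beta_p:=\sum_{m\ge1}m|b(p^m)|p^{-m/2}$, and fix an integer $m_0\ge2/\delta$. Then $\beta_p\ll p^{-\delta}$, and the terms with $m>m_0$ contribute $O(p^{-2})$ to $\beta_p$. Hence (B) implies that $\sum_{z<p\le z^2}\beta_p^2\ll1$ for $z\ge1$. Summing over such ranges, we obtain
\begin{equation}\label{beta}
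\sum_p\beta_p^3\ll1,\qquad \sum_p\beta_p^2p^{-\sigma}\log p\ll\frac1\sigma\quad(\sigma>0).
\end{equation}

Let $\ell_1=\lceil\LL^2\rceil$ and $\ell_{j+1}=\lceil\log^2\ell_j\rceil$, and let $J$ be the last index with $\ell_J\ge\ell_*$. Thus $\ell_J\le e^{\sqrt{\ell_*}}$ and $\sum_{j\le J}1/\ell_j\le2/\ell_*$. We assume that $Y\ge\ell_J^2$. With $U_0=1$ and $U_j=T^{1/\ell_j^2}$, we have
\begin{equation}\label{block}
\sum_{U_{j-1}<p\le U_j}\beta_p^2\ll\sqrt{\ell_j}.
\end{equation}
For $1\le j\le J$, define
\[ P_j(t):=\sum_{U_{j-1}<p\le U_j}\ \sum_{m:\,p^m\le U_j^{m_0}}\frac{b(p^m)}{p^{m(s_0+it)}},\qquad e_j(z):=\sum_{n\le\ell_j}\frac{z^n}{n!}. \]
The terms excluded from $P_j$ by the condition on $m$ have moduli summing to $O(1/U_j)$. We set
\[ P:=\sum_jP_j,\qquad S_j:=\Real P_j,\qquad S:=\Real P,\qquad M:=\prod_je_j(-P_j). \]

To control the truncations, put $c:=2+2B/\kappa$ and
\begin{gather*}
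\varrho:=\sup_{|\zeta_j|\le c|P_j|}\Big|\prod_je_j(\zeta_j)e^{-\zeta_j}-1\Big|,\qquad \Xi:=\sum_j\Big|\frac{8cP_j}{\ell_j}\Big|^{2\ell_j},\\
\rho:=\prod_j\big(1+e^{-\ell_j+16c|P_j|}\big)-1.
\end{gather*}
We have $|e_j(\zeta)e^{-\zeta}-1|\le e^{-\ell_j+4|\zeta|}$ and $|\zeta/\ell|^{2\ell}\le e^{-2\ell+2|\zeta|}$. Consequently
\begin{equation}\label{trunc}
|Me^P-1|\le\varrho\le\rho,\qquad \Xi\le\rho,\qquad \varrho\le\half\ \text{ when }\Xi\le1.
\end{equation}

We now replace the numbers $p^{-it}$ by independent random variables $z_p$, uniformly distributed on the unit circle. We keep the same notation for the resulting random variables, dropping $t$, and write $\E$ for expectation. Then $S=\sum_pZ_p$, where $Z_p$ is a function of $z_p$ with mean zero and $|Z_p|\le\beta_p$. By (B),
\[ \varsigma^2:=\E S^2=\frac\kappa2\LL+O(\log Y). \]
Indeed, $S$ involves only prime powers $n\le T$, and up to a negligible error it involves all prime powers $n\le T^{1/Y}$. On the latter range, the factor $n^{-2y}\ge1-2y\log n$ changes the variance by $O(1)$.

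For $0\le x\le B\LL$, let
\[ k:=x/\varsigma^2\le3B/\kappa,\qquad \mathfrak m:=\varsigma^{-1}\E e^{kS}. \]
We let $\omega$ denote either the constant $1$ or the weight $\mathfrak m^{-1}e^{kS}(1+|S-x|)^{-2}$.

\begin{lemma}\label{model}
We have $\E e^{kS}\asymp e^{k^2\varsigma^2/2}$ and $\E\big(e^{kS}\mathbf 1_{|S-x|\le1}\big)\gg\mathfrak m$. Further, let $g=\sum_pg_p$ be a finite sum, where $g_p$ is a function of $z_p$ with mean zero, $|g_p|\le\gamma_p\beta_p$, and $\gamma_p\le4$. With $[g]:=\sum_p\gamma_p\beta_p^2$, we have
\[ \E\,\omega e^{|g|}(1+\rho)^4\ll e^{C[g]},\qquad \E\,\omega\big((1+\rho)^4-1\big)\ll e^{-\ell_*/2}. \]
\end{lemma}

\begin{proof}
By Taylor expansion and \eqref{beta}, $\log\E e^{kS}=k^2\varsigma^2/2+O(1)$. Under the probability measure with density proportional to $e^{kS}$, the $Z_p$ remain independent, and $S$ has mean $x+O(1)$ and variance $\varsigma^2+O(1)$. The error in the Berry--Esseen theorem is $O(\varsigma^{-3})$, again by \eqref{beta}. This proves the first two assertions.

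We next show that
\begin{equation}\label{mgf}
\E\,\omega e^{\Real g}\ll e^{C[g]},
\end{equation}
under the weaker assumption that $\gamma_p\le8+128c$. Since $g_p$ has mean zero,
\[ \E e^{kZ_p+\Real g_p}=\big(1+O(\gamma_p\beta_p^2)\big)\E e^{kZ_p}. \]
Hence $\E e^{kS+\Real g}\le e^{C[g]}\E e^{kS}$. With $k=0$, this is \eqref{mgf} for $\omega=1$. Under the measure with density proportional to $e^{kS+\Real g}$, the $z_p$ are independent, with densities bounded above and below. So $S$ has variance $\asymp\varsigma^2$, and by the Berry--Esseen theorem it lies in any given unit interval with probability $O(1/\varsigma)$. This proves \eqref{mgf} for the second weight.

Finally, we expand the product in
\[ (1+\rho)^4\le\prod_j\big(1+15e^{-\ell_j+64c|P_j|}\big), \]
and apply the inequality $e^{|\zeta|}\le\sum_{n=0}^3e^{2\Real(i^n\zeta)}$ to $g$ and to each $64cP_j$. By \eqref{mgf} and \eqref{block}, a set $\mathcal J$ of indices contributes
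\[ \ll e^{C[g]}\prod_{j\in\mathcal J}60e^{-\ell_j+C\sqrt{\ell_j}}. \]
Summing over all $\mathcal J$ gives the first estimate. Taking $g=0$ and summing over nonempty $\mathcal J$ gives the second.
\end{proof}

\begin{lemma}\label{moll}
For all real $r$,
\begin{align*}
\E\,\omega(1+\rho)^2|D(\half+ir)M|^2&\ll(Y+|r|\log T)^C,\\
\E\,\omega(1+\rho)^2|D(s_0)M-1|^2&\ll e^{-\ell_*/2}+1/Y.
\end{align*}
\end{lemma}

\begin{proof}
Let $\Lambda_p(s):=\sum_mb(p^m)z_p^mp^{-ms}$ and $E(s):=\exp\sum_{p\le T}\Lambda_p(s)$. Write $w(\alpha)=\int\widehat w(\xi)e^{i\xi\alpha}d\xi$. Then $\widehat w$ decays rapidly, $\int\widehat w=1$, and
\begin{equation}\label{fourier}
D(s)=\int\widehat w(\xi)E\Big(s-\frac{i\xi}{\log T}\Big)d\xi\qquad(\Real s\ge\half).
\end{equation}
We have $E(s)e^{-P}=e^{g+O(1/\log T)}$, where
\[ g:=\sum_{p\le T}\Lambda_p(s)-\sum_{p\le U_J}\Lambda_p(s_0). \]
For $\Real s\ge1/2$, we may take $\gamma_p=\min(2,|s-s_0|\log p)$ when $p\le U_J$ and $\gamma_p=1$ when $U_J<p\le T$. This gives $[g]\ll\log(Y+|s-s_0|\log T)$. By \eqref{trunc} and Lemma~\ref{model} applied to $2g$,
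\begin{equation}\label{crude}
\E\,\omega(1+\rho)^2|E(s)M|^2\ll(Y+|s-s_0|\log T)^C.
\end{equation}
The first estimate follows from \eqref{fourier} and Minkowski's inequality.

Now let $s=s_0-i\xi/\log T$ with $|\xi|\le\sqrt Y$. We may then take $\gamma_p=p^{-y}|\xi|\log p/\log T$ when $p\le U_J$, and $\gamma_p=p^{-y}\le e^{-Y/\ell_J^2}$ when $U_J<p\le T$. For large $Y$, we have $\gamma_p\le Y^{-1/2}$ and, by \eqref{beta}, $[g]\ll Y^{-1/2}$. By convexity, $|e^g-1|\le Y^{-1/2}e^{\sqrt Y|g|}$. Hence
\[ |E(s)M-1|\ll Y^{-1/2}e^{\sqrt Y|g|}(1+\rho)+\rho. \]
Lemma~\ref{model}, applied to $2\sqrt Yg$, shows that
\[ \E\,\omega(1+\rho)^2|E(s)M-1|^2\ll1/Y+e^{-\ell_*/2}. \]
We insert this in \eqref{fourier}. The range $|\xi|>\sqrt Y$ is covered by \eqref{crude} and the decay of $\widehat w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{regular}]
For each part, we will find a probability measure on $I$ whose expectation $\E'$ satisfies
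\begin{equation}\label{three}
\begin{gathered}
\E'\,\Xi\ll e^{-\ell_*/2},\qquad \E'|D(s_0+it)M(t)-1|^2\ll e^{-\ell_*/2}+1/Y,\\
\E'|D(\half+it+ir)M(t)|^2\ll(Y+|r|\log T)^C\qquad(r\in\mathbb R).
\end{gathered}
\end{equation}
By Jensen's inequality, the last bound implies that
\[ \log^+|D(\half+it)M(t)|+\int K_y(r)\log^+|D(\half+it+ir)M(t)|\,dr \]
has expectation $O(\log Y)$. By Markov's inequality, outside a set of probability
\begin{equation}\label{bad}
O\big(e^{-\ell_*/2}+Y^{-1/2}\log Y\big),
\end{equation}
this quantity is at most $\sqrt Y-1$, and also $\Xi\le1$ and $|D(s_0+it)M(t)-1|\le1/2$. At such points $1/2\le|M|e^S\le3/2$ by \eqref{trunc}, so they are regular.

\smallskip
(i) We use normalized Lebesgue measure. For large $\ell_*$, the Dirichlet polynomials $P_j^{\ell_j}$ and $DM$ have length at most $T^{\nu_2+2m_0/\ell_*}\le H$. The mean value theorem \cite{MV} says that
\[ \int_I\Big|\sum_{n\le H}c_nn^{-it}\Big|^2dt\ll H\sum_{n\le H}|c_n|^2. \]
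So \eqref{three} follows from \eqref{trunc} and Lemmas~\ref{model} and \ref{moll} with $\omega=1$. For large $\ell_*$ and $T$, the quantity \eqref{bad} is less than $\varepsilon$.

The mean value theorem also shows that $S-S_1$ has mean square $O(\log\LL)$. Since $P_1$ has length $T^{o(1)}$, each fixed moment of $S_1$ on $I$ differs by $o(1)$ from the corresponding moment on the polytorus. There $S_1$ is a sum of independent, uniformly bounded variables with mean zero and total variance $\sim\kappa\LL/2$. Asymptotic normality follows by the method of moments.

\smallskip
(ii) Fix a smooth even function $\psi\ge0$, supported in $[-1,1]$, with integral $1$. Put $\Psi(r):=\int\psi(\xi)e^{i\xi r}d\xi$. Then $\Psi(r)\ll(1+|r|)^{-2}$, and $\Psi\ge1/2$ on $[-1,1]$. We define
\[ N:=\int\psi(\xi)e^{-i\xi x}\prod_je_j\big((k/2+i\xi)S_j\big)\,d\xi. \]
The entire function $\prod_je_j(\zeta S_j)e^{-\zeta S_j}-1$ is bounded by $\varrho$ for $|\zeta|\le c$. By Cauchy's estimates, its first two derivatives are $O(\varrho)$ at the points $\zeta=k/2+i\xi$ with $|\xi|\le1$. Integrating by parts twice, we obtain the pointwise formula
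\begin{equation}\label{N}
N=e^{kS/2}\Big(\Psi(S-x)+O\big(\varrho\,(1+|S-x|)^{-2}\big)\Big),
\end{equation}
valid both on $I$ and on the polytorus. With the second choice of $\omega$, it gives
\begin{equation}\label{Nup}
|N|^2(1+|S-x|)^2\ll\mathfrak m\,\omega\,(1+\rho)^2.
\end{equation}
By Lemma~\ref{model}, the main term in \eqref{N} has mean square $\asymp\mathfrak m$, and the error term has mean square $O(\mathfrak m e^{-\ell_*/2})$. Thus $\E|N|^2\asymp\mathfrak m$ when $\ell_*$ is large.

Consider the product of $|N|^2$ with any one of
\[ 1,\quad (S-x)^2,\quad \Xi,\quad |D(s_0+it)M-1|^2,\quad |D(\half+it+ir)M|^2. \]
It is a linear combination of terms $(m/n)^{it}$ with $m,n\le T^{\nu_2+O(1/\ell_*)}$. The moduli of its coefficients sum to at most $T^{2\nu_2+O(1/\ell_*)}$. For $m\ne n$, the mean of $(m/n)^{it}$ over $I$ is $O(\max(m,n)/H)$. Since $\nu_2\le\theta/10$, the mean of the product over $I$ differs from its expectation on the polytorus by $O(T^{-\theta/2})$, uniformly in $r$ and $x$. This error is negligible, because $\mathfrak m\ge1/\varsigma$.

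It follows that $\int_I|N|^2dt\asymp H\mathfrak m$. We take the probability measure on $I$ with density proportional to $|N|^2$. By \eqref{trunc}, \eqref{Nup}, and Lemmas~\ref{model} and \ref{moll}, it satisfies \eqref{three} and also $\E'(S-x)^2\ll1$. Hence there is a constant $R$, independent of $Y$, such that the regular points with $\Xi\le1$ and $|S-x|\le R$ have probability at least $1/2$. At these points $|N|^2\ll e^{kx}$ by \eqref{N}. Their Lebesgue measure is therefore
\[ \gg H\mathfrak m e^{-kx}\asymp H\varsigma^{-1}e^{-x^2/(2\varsigma^2)}\gg_Y H\LL^{-1/2}e^{-x^2/(\kappa\LL)}.\qedhere \]
\end{proof}

\section{Final remarks}\label{sfinal}

Theorem~\ref{main} is one-sided, and it does not settle Selberg's central limit theorem for $d\ge3$. Our argument does not exclude that $L$ is as large as a power of $T$ on a set of positive proportion. It shows instead that the set where $L$ falls short of its partial sum has to be paid for by a set of comparable measure on which $L$ is large.

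The constant $2\theta/d$ is the ratio of two lengths on the logarithmic scale. One is the length $T^\theta$ up to which the mean value theorem controls a partial sum, and the other is the length $T^{d/2}$ of the approximate functional equation. Section~\ref{smain} uses the restriction $\nu_2<\theta$ only through Lemma~\ref{regular}. If part (i) of that lemma could be proved for longer partial sums, the constant in \eqref{clt} would improve in proportion. We do not know whether (A) and (B) alone allow a better constant.

\end{document}
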